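\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}

\title{Absence of Zeros and Deterministic Counting of Colorings\\ with $3\Delta/2$ Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Delta$ be a sufficiently large integer and let $q\ge 3\Delta/2$. We prove that the partition functions of the anti-ferromagnetic $q$-state Potts model on graphs of maximum degree at most $\Delta$ have a common zero-free complex neighborhood of $[0,1]$. For triangle-free graphs $q\ge 4\Delta/3$ suffices. The best previous constants we know of are $1.809$ and $1.7633$, respectively.

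It follows that proper $q$-colorings can be counted approximately in deterministic polynomial time in the same ranges. The main step is a maximum principle for the Poisson equation of the Glauber dynamics.
\end{abstract}

\section{Introduction}

How many colors are needed before the proper $q$-colorings of a graph of maximum degree $\Delta$ can be counted approximately in polynomial time? For even $q<\Delta$ the problem is NP-hard~\cite{GSV}, and it is conjectured to be tractable for $q\ge\Delta+2$. This paper concerns deterministic algorithms, and the zero-free regions from which Barvinok's interpolation method~\cite{Bar,PR} produces them.

\paragraph{The partition function of the Potts model.}
For a finite simple graph $G$, a positive integer $q$ and $w\in\mathbb C$, let
\[
Z_G(q;w)=\sum_{\sigma:V(G)\to[q]}w^{m(\sigma)},
\]
where $m(\sigma)$ counts the monochromatic edges. The anti-ferromagnetic range is $w\in[0,1]$. At $w=1$ the sum is trivial, and at $w=0$ it counts proper colorings. A zero-free neighborhood of $[0,1]$ that does not depend on $G$ allows one to interpolate between the two.

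\paragraph{Earlier zero-free regions.}
Such a neighborhood was found for $q\ge e\Delta+1$ by Bencs, Davies, Patel and Regts~\cite{BDPR}, and for $q\ge2\Delta$ by Liu, Sinclair and Srivastava~\cite{LSS}. The latter paper also treats triangle-free graphs with $q\ge1.7633\Delta+O(1)$. Bencs, Berrekkal and Regts~\cite{BBR} were the first to go below $2\Delta$ on general graphs, reaching $q\ge1.998\Delta$.

Shao and Shi~\cite{SS} then proved that coupling independence implies zero-freeness. They obtained $q\ge11\Delta/6$ for all $\Delta$, and $q\ge1.809\Delta$ for $\Delta\ge125$. These are the thresholds of the couplings of Vigoda~\cite{Vig} and of Carlson and Vigoda~\cite{CV}. Deterministic counting at these thresholds had been achieved earlier by Chen, Feng, Guo, Zhang and Zou~\cite{CFGZZ}. To our knowledge, $1.809$ is the current record on general graphs, both for zero-freeness and for deterministic counting.

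\paragraph{Spectral gaps.}
Randomized algorithms have recently moved further, by means of Bochner-type inequalities for the Glauber dynamics (see~\cite{BCDP} for the method). For large $\Delta$, Chen and Liu~\cite{CL} proved a spectral gap for $q\ge(1+\gamma)\Delta$ at girth five. On general graphs, Li and Oveis Gharan~\cite{LO} reached $1.7408\Delta$, and Yang~\cite{Yang} reached $(1+1/e+\gamma)\Delta\approx1.368\Delta$. A spectral gap controls influences in $\ell_2$. Coupling independence asks for control in $\ell_1$, so these results do not supply the hypothesis of~\cite{SS} or~\cite{CFGZZ}.

\paragraph{Our contributions.}
We use a Bochner-type expansion at one vertex at a time, and combine the resulting inequalities through a maximum principle. This gives the stronger kind of control.

\begin{theorem}\label{thm:main}
There is an absolute constant $\Delta_0$ with the following property. Let $\Delta\ge\Delta_0$ and $q$ be integers, and assume one of the following.
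\begin{itemize}
\item[(a)] $q\ge\frac32\Delta$, and $\cG$ is the class of graphs of maximum degree at most $\Delta$.
\item[(b)] $q\ge\frac43\Delta$, and $\cG$ is the class of triangle-free graphs of maximum degree at most $\Delta$.
\end{itemize}
Then there is an open set $\mathcal U\subset\mathbb C$ containing $[0,1]$ such that $Z_G(q;w)\ne0$ for all $G\in\cG$ and $w\in\mathcal U$.
\end{theorem}

Together with~\cite{LSS}, part (a) gives the conclusion for every $\Delta\ge3$ and $q\ge\frac32\Delta+\Delta_0$. Part (b) improves the triangle-free bound, as asked for at the end of~\cite{BBR}. Interpolation~\cite{Bar,PR}, applied as in~\cite[Corollary 1]{BDPR}, has the following consequence.

\begin{corollary}
Fix $\Delta$, $q$ and $\cG$ as in Theorem~\ref{thm:main}, and fix $w\in[0,1]$. There is a deterministic algorithm that, given $\delta>0$ and an $n$-vertex graph $G\in\cG$, approximates $Z_G(q;w)$ within a factor $e^{\delta}$ in time polynomial in $n/\delta$.
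\end{corollary}

Since $4/3<1+1/e$, case (b) needs fewer colors than any algorithm we know of for triangle-free graphs, including randomized ones. On the other hand, we do not reach the conjectured range $q\ge\Delta+2$, and case (a) needs more colors than Yang's randomized algorithm. We have not computed $\Delta_0$, and we obtain nothing new for small $\Delta$.

\paragraph{Organization and conventions.}
Section~\ref{sec:setup} reduces Theorem~\ref{thm:main} to an inequality for the Glauber dynamics and outlines its proof. Sections~\ref{sec:pairs} and~\ref{sec:available} contain the estimates common to both cases. We prove the simpler case (b) in Section~\ref{sec:tf}, and case (a) in Sections~\ref{sec:refined} and~\ref{sec:general}. All constants hidden in $O(\cdot)$ are absolute.

\section{Outline of approach and setup}\label{sec:setup}

\subsection{Definitions and expanded theorem statement}

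A \emph{pinning} $\tau$ of $G$ is a coloring, not necessarily proper, of some of its vertices. The other vertices are \emph{free}. We write $V$ for the set of free vertices and $N(v)$ for the set of free neighbors of $v$. For $\sigma\in[q]^V$, let $m^\tau(\sigma)$ count the edges that are monochromatic under $\sigma\cup\tau$ and have a free endpoint. Put
\[
Z^\tau_G(w)=\sum_{\sigma\in[q]^V}w^{m^\tau(\sigma)},\qquad \mu(\sigma)=\frac{w^{m^\tau(\sigma)}}{Z_G^\tau(w)}.
\]
If $q>\Delta$, greedy coloring shows that $Z_G^\tau>0$ on $[0,1]$. So the Gibbs measure $\mu$ is well defined and depends continuously on $w\in[0,1]$.

Expectations, inner products and norms refer to $\mu$. Let $P_v$ be conditional expectation given the colors of all vertices other than $v$, and let
\[
Q_v=\mathrm{Id}-P_v,\qquad \cL=\sum_{v\in V}Q_v .
\]
Each $Q_v$ is an orthogonal projection, and $-\cL$ generates the Glauber dynamics.

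\begin{theorem}\label{thm:expanded}
There are absolute constants $\Delta_0$ and $K$ such that the following holds in both cases of Theorem~\ref{thm:main}. For every $G\in\cG$, every pinning, every $w\in(0,1]$ and every $F:[q]^V\to\mathbb R$,
\[
\max_{v\in V}\|Q_vF\|\le K\max_{v\in V}\|Q_v\cL F\|.
\]
\end{theorem}

To pass to complex zeros we use the following special case of the theorem of Shao and Shi.

\begin{theorem}[{\cite[Theorem 3.1]{SS}}]\label{thm:SS}
Let $\Delta\ge2$ and $q\ge\Delta+1$. Let $\cG$ be a class of graphs of maximum degree at most $\Delta$ that is closed under induced subgraphs. Suppose that there is a constant $C$ with the following property. For all $G\in\cG$, pinnings $\tau$, free vertices $r$, colors $a,b$ and $w\in[0,1]$, the Gibbs measures of the pinnings $\tau\cup\{r\mapsto a\}$ and $\tau\cup\{r\mapsto b\}$ have a coupling with expected Hamming distance at most $C$. Then there is an open neighborhood of $[0,1]$ on which $Z_G^\tau$ does not vanish, for all $G\in\cG$ and all $\tau$.
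\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We verify the hypothesis of Theorem~\ref{thm:SS}. By continuity, it suffices to find a constant $C$ that works for all $w\in(0,1]$.

Let $\mu$ be the Gibbs measure of $(G-r,\tau)$ and let $U$ be the set of free neighbors of $r$. The measure $\mu_a$ with $r$ pinned to $a$ has density $f/\E f$ with respect to $\mu$, where $f(\sigma)=w^{|\{u\in U:\sigma_u=a\}|}$. Given all other colors, a vertex receives color $a$ with probability at most $1/(q-\Delta)\le3/\Delta$. Hence $\E f\ge(1-3/\Delta)^\Delta\ge e^{-4}$ for large $\Delta$.

Let $g$ be $1$-Lipschitz for the Hamming distance, so that $\|Q_vg\|\le1$ for all $v$. As $w>0$, the kernel of $\cL$ consists of the constants, and we can solve $\cL F=g-\E g$. Since $Q_vf=0$ for $v\notin U$, Theorem~\ref{thm:expanded} gives
\[
|\E_{\mu_a}g-\E g|=\frac{|\langle f,\cL F\rangle|}{\E f}\le e^4\sum_{u\in U}|\langle Q_uf,Q_uF\rangle|\le e^4K\Delta .
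\]
The same holds for $\mu_b$. By Kantorovich--Rubinstein duality we may take $C=2e^4K\Delta$.
\end{proof}

The Poisson equation is used in this way in Stein's method for Glauber dynamics~\cite{BN,RR}.

\subsection{Outline of proof and more definitions}

Suppose that Theorem~\ref{thm:expanded} fails in one of the two cases. Then there is a sequence of instances $(\Delta,q,G,\tau,w,F)$ with $\Delta\to\infty$ and, after rescaling $F$,
\begin{equation}\label{eq:contra}
\max_v\|Q_vF\|=1,\qquad \max_v\|Q_v\cL F\|=o(1).
\end{equation}
We fix this sequence until the end of Section~\ref{sec:general} and derive a contradiction. All $o(\cdot)$ terms refer to it, and are uniform over vertices, sets of vertices and colors. Let $\alpha=1/2$ in case (a) and $\alpha=1/3$ in case (b), and put
\[
\eps=\frac1{\alpha\Delta},\qquad \bar w=1-w.
\]

Let $n_v^c(\sigma)$ be the number of neighbors of $v$, free or pinned, that have color $c$. Define
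\[
\Lambda_v=\sum_{c}w^{n_v^c},\qquad p_v^c=\frac{w^{n_v^c}}{\Lambda_v}.
\]
Thus $\Lambda_v$ is a weighted count of the colors available at $v$, and $p_v^c$ is the conditional probability that $v$ has color $c$. We have $\Lambda_v\ge\alpha\Delta$ and $p_v^c\le\eps$. Write $\sigma^{v,c}$ for $\sigma$ with $v$ recolored $c$. For every function $f$,
\begin{equation}\label{eq:resample}
\E\big[\one_{\sigma_v=c}\,f(\sigma)\big]=\E\big[p_v^c(\sigma)\,f(\sigma^{v,c})\big].
\end{equation}
Recoloring one vertex changes $\Lambda_v$ by at most $1$. Therefore
\begin{equation}\label{eq:change}
p_v^c(\sigma^{u,c})=(1+O(\eps))\,w\,p_v^c(\sigma)\qquad\text{if }u\in N(v)\text{ and }\sigma_u\ne c.
\end{equation}

Put $X_v=Q_vF$ and $x_v^c(\sigma)=X_v(\sigma^{v,c})$. The proof compares the following quantities:
\begin{align*}
A_v&=\|X_v\|^2=\E\sum_cp_v^c\,(x_v^c)^2\le1,\\
D_v&=\sum_{u\ne v}D_{vu},\quad\text{where }D_{vu}=\|Q_uX_v\|^2,\\
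B_{uv}&=\bar w\,\E\sum_cp_u^c\,p_v^c\,x_u^c\,x_v^c\qquad\text{for adjacent }u,v.
\end{align*}
For $U\subseteq V$ with $|U|\le\Delta$, let $e(U)$ be the number of edges inside $U$ and let $I_U^c=\{u\in U:\sigma_u=c\}$. Define
\[
T_U^c=\sum_{u\in U}p_u^cx_u^c,\qquad
W(U)=\E\sum_c\one_{I_U^c=\emptyset}\,(T_U^c)^2,\qquad
W^*(U)=\max_{U'\subseteq U}W(U').
\]
Cauchy--Schwarz gives $W^*(U)\le\eps|U|^2$. Finally, let
\[
z(U)=\ell e^{-\rho},\qquad\text{where }\ell=\alpha\Delta+|U|\text{ and }\rho=\frac{|U|+\eps\,e(U)}{\ell}.
\]
Note that $\rho=O(1)$, so $z(U)$ has order $\Delta$.

There are three steps. First, we show that $A_v+D_v+\sum_{u\in N(v)}B_{uv}=o(1)$ for every $v$. This is an approximate discrete form of the Helffer--Sj\"ostrand equation~\cite{HS}. Second, we bound the sum of the $B_{uv}$ over $u\in U\subseteq N(v)$ in terms of $W^*(U)/z(U)$, where $z(U)$ serves as a lower bound for $\Lambda_v$. Third, we bound $W(U)$ by the quantities $A$, $D$ and $B$ at the vertices of $U$. Going once around this loop loses a factor smaller than $1$, which contradicts~\eqref{eq:contra}.

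Sorting the cross terms by color, and localizing them at a vertex and a subset of its neighbors, are ideas of Li and Oveis Gharan~\cite{LO}; see also~\cite{CL,Haqi}. The view of a color class as a hard-core model is central in~\cite{Yang}.

\section{Basic bounds for pairs of vertices}\label{sec:pairs}

\begin{lemma}\label{lem:balance}
For every $v\in V$ we have $D_v=O(1)$ and
\[
A_v+D_v+\sum_{u\in N(v)}B_{uv}=o(1).
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:contra},
\[
A_v+\sum_{u\ne v}\langle X_u,X_v\rangle=\langle X_v,Q_v\cL F\rangle=o(1).
\]
If $u$ and $v$ are not adjacent, then $Q_u$ and $Q_v$ commute, so $\langle X_u,X_v\rangle=D_{vu}$. For adjacent $u,v$ we claim that
\begin{equation}\label{eq:edge}
\langle X_u,X_v\rangle=D_{vu}+B_{uv}+O\big(\eps\sqrt{D_{vu}}+\eps^2\big),\qquad |B_{uv}|\le\eps .
\end{equation}
The errors in~\eqref{eq:edge} sum to $O(\sqrt{D_v/\Delta}+1/\Delta)$. So the claim gives first $D_v=O(1)$ and then the lemma.

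To prove the claim, condition on the colors of all vertices other than $u,v$. Until the last line of the proof, norms and expectations are conditional. The probability that $(\sigma_u,\sigma_v)=(i,j)$ is proportional to $a_ib_j(1-\bar w\one_{i=j})$, where $a,b$ are probability vectors with entries at most $\eps$. The two marginals are $(1+O(\eps))a_i$ and $(1+O(\eps))b_j$.

Let $f=f(\sigma_u)$ and $g=g(\sigma_v)$ have mean zero. Then $\sum_ia_if(i)=O(\eps)\|f\|$, and similarly for $g$. Hence
\begin{equation}\label{eq:fg}
\langle f,g\rangle=-\bar w\sum_ca_cb_cf(c)g(c)+O(\eps^2)\|f\|\|g\|=O(\eps)\|f\|\|g\|.
\end{equation}
In particular, $\|P_uf\|=O(\eps)\|f\|$ and $\|P_vg\|=O(\eps)\|g\|$.

Now write $F=\text{const}+f+g+h$, with $f,g$ as above and $h$ orthogonal to all functions of $\sigma_u$ and all functions of $\sigma_v$. Then
\[
X_u=h+f-P_uf,\qquad X_v=h+g-P_vg,\qquad Q_uX_v=h-Q_uP_vg.
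\]
With $\nu=\|X_u\|+\|X_v\|$, it follows that $\|f\|,\|g\|,\|h\|=O(\nu)$ and $\|h\|\le\|Q_uX_v\|$. Since $P_vf=f$ and $P_ug=g$, it also follows that
\[
\langle X_u,X_v\rangle=\|h\|^2-\langle f,g\rangle+O(\eps^2\nu^2)=\|Q_uX_v\|^2-\langle f,g\rangle+O(\eps^2\nu^2).
\]

Consider the bilinear form $\mathcal B(Y,Y')=\E\sum_cp_u^cp_v^c\,Y(\sigma^{u,c})Y'(\sigma^{v,c})$. By Cauchy--Schwarz and~\eqref{eq:resample}, $|\mathcal B(Y,Y')|\le\eps\|Y\|\|Y'\|$. We always have $p_u^cp_v^c\le(1+O(\eps))a_cb_c$. A matching lower bound holds unless $c\in\{\sigma_u,\sigma_v\}$, which has probability $O(\eps)$. So $\E[p_u^cp_v^c]=(1+O(\eps))a_cb_c$, and~\eqref{eq:fg} gives $\bar w\mathcal B(f,g)=-\langle f,g\rangle+O(\eps^2\nu^2)$. Both $\|X_u-f\|$ and $\|X_v-g\|$ are at most $\|h\|+O(\eps\nu)$. Therefore
\[
\langle X_u,X_v\rangle=\|Q_uX_v\|^2+\bar w\mathcal B(X_u,X_v)+O\big(\eps\nu\|Q_uX_v\|+\eps^2\nu^2\big).
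\]
Averaging over the conditioning, with Cauchy--Schwarz and $A_u,A_v\le1$, proves~\eqref{eq:edge}.
\end{proof}

The next lemma says that $D_{vu}$ controls how $x_v^c$ changes when $u$ takes the same color $c$.

\begin{lemma}\label{lem:same}
For distinct $u,v\in V$,
\[
\sum_c\E\Big[\one_{\sigma_u\ne c}\;p_u^c(\sigma)\,p_v^c(\sigma^{u,c})\big(x_v^c(\sigma^{u,c})-x_v^c(\sigma)\big)^2\Big]\le(1+O(\eps))D_{vu}.
\]
\end{lemma}

\begin{proof}
If $\sigma_u\ne c$, then $p_u^c(\sigma)p_v^c(\sigma^{u,c})\le(1+O(\eps))\,p_v^c(\sigma)p_u^c(\sigma^{v,c})$. For non-adjacent vertices the two products are equal, and for adjacent vertices this follows from~\eqref{eq:change}. By~\eqref{eq:resample} at $v$, the sum in the lemma is thus at most $1+O(\eps)$ times
\[
\E\Big[p_u^{\sigma_v}(\sigma)\big(X_v(\sigma^{u,\sigma_v})-X_v(\sigma)\big)^2\Big].
\]
Condition on all colors except that of $u$, and write $c=\sigma_v$. Let $\theta$ be the conditional variance of $X_v$. The conditional expectation of the integrand is
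\[
p_u^c\big((X_v(\sigma^{u,c})-P_uX_v)^2+\theta\big)\le(1+\eps)\theta.
\]
Since $\E\theta=D_{vu}$, the lemma follows.
\end{proof}

\section{The number of available colors}\label{sec:available}

When the neighborhood of $v$ is sparse, colors repeat on it, and $\Lambda_v$ is typically much larger than $q-\Delta$. This is the local uniformity of Dyer and Frieze~\cite{DF}, and a version allowing edges in the neighborhood is used in~\cite{BBR}. We need such a bound under the unknown weight $X_v^2$. For this we prove a pointwise inequality with a correction term whose weighted average is small. The argument is related to the local occupancy method~\cite{DKPS}.

Let $U\subseteq V$ with $|U|\le\Delta$, and fix an order on $U$. For $\lambda\in[0,\eps]^U$ and $I\subseteq U$, put
\[
\pi(I)=w^{e(I)}\prod_{u\in I}\lambda_u,\qquad \Xi=\sum_{I\subseteq U}\pi(I).
\]
Let $\mathbf I$ be a random set with law $\pi/\Xi$. Let $d_u$ be the number of neighbors of $u$ that come after it in $U$, and let $\gamma_u=1+\eps(1+d_u)$. Then $\gamma_u=O(1)$ and $\sum_u\gamma_u=\rho\ell+O(1)$.

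The following is a chain rule argument in the style of Radhakrishnan~\cite{Rad}.

\begin{lemma}\label{lem:entropy}
We have $\log\Xi\le\sum_{u\in U}\gamma_u\Pr[u\in\mathbf I]$.
\end{lemma}

\begin{proof}
We use induction on $|U|$, the empty set being trivial. Let $u$ be the first vertex and write $\Xi=\Xi_0+\lambda_u\Xi_1$. Here $\Xi_0$ is the corresponding sum for $U\setminus\{u\}$, and $\Xi_1$ is the same sum with $\lambda$ multiplied by $w$ at the neighbors of $u$. With $p=\Pr[u\in\mathbf I]=1-\Xi_0/\Xi$,
\[
\log\Xi=(1-p)\log\Xi_0+p\log\Xi_1-(1-p)\log(1-p)+p\log(\Xi/\Xi_1).
\]
By induction, the first two terms together are at most $\sum_{u'\ne u}\gamma_{u'}\Pr[u'\in\mathbf I]$. The third is at most $p$. Deleting the neighbors of $u$ shows that $\Xi_0\le(1+\eps)^{d_u}\Xi_1$. So $\Xi/\Xi_1\le(1+\eps)^{d_u+1}$, and the last term is at most $p\eps(1+d_u)$.
\end{proof}

\begin{lemma}\label{lem:pointwise}
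Let $U\subseteq N(v)$. There are functions $\Psi_u=O(1)$, $u\in U$, such that at every $\sigma$,
\[
\Lambda_v\ge z(U)+\sum_{u\in U}Q_u\Psi_u-O(1).
\]
\end{lemma}

\begin{proof}
First fix $\lambda\in[0,\eps]^U$. Put $\lambda_u(I)=\lambda_uw^{|N(u)\cap I|}$ and
\[
f(I)=\one_{I=\emptyset}+e^{-\rho}\sum_{u\in U}\gamma_u\lambda_u(I).
\]
Let $\bar f$ be the mean of $f(\mathbf I)$. The mean of $\lambda_u(\mathbf I)$ is at least $\Pr[u\in\mathbf I]$. So Lemma~\ref{lem:entropy} and convexity of the exponential give
\begin{equation}\label{eq:fbar}
\bar f\ge\frac1\Xi+e^{-\rho}\log\Xi\ge e^{-\rho}(1+\rho).
\end{equation}
Write $u>I$ if $u\in U$ comes after every element of $I$. Define
\[
\Phi(I)=\sum_{J\subseteq\{u:\,u>I\}}w^{e(I\cup J)-e(I)}\Big(\prod_{u\in J}\lambda_u\Big)\big(f(I\cup J)-\bar f\,\big).
\]
Then $\Phi(\emptyset)=0$. Splitting the sum according to the first element of $J$ gives
\begin{equation}\label{eq:Phi}
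f(I)-\bar f=\Phi(I)-\sum_{u>I}\lambda_u(I)\Phi(I\cup\{u\}).
\end{equation}
We have $\Xi\ge1$ and $\sum_J\prod_{u\in J}\lambda_u\le e^{\eps\Delta}=O(1)$. Hence $f$, $\bar f$, $\Phi$ and their first partial derivatives in $\lambda$ are all $O(1)$ on $[0,\eps]^U$.

Now fix $\sigma$. At least $\ell$ colors do not appear on the neighbors of $v$ outside $U$, pinned ones included. Let $\cC$ consist of the first $\lceil\ell\rceil$ such colors. It does not depend on the colors in $U$. For $c\in\cC$, apply the construction above with
\[
\lambda_u^c=w^{\,n_u^c-|N(u)\cap I_U^c|}/\Lambda_u ,
\]
and call the resulting functions $f^c$ and $\Phi^c$. Then $\lambda^c_u(I_U^c)=p_u^c$. Since $\sum_cp_u^c=1$,
\[
\sum_{c\in\cC}f^c(I_U^c)\le\Lambda_v+e^{-\rho}\sum_u\gamma_u=\Lambda_v+e^{-\rho}\rho\ell+O(1).
\]
Combining this with~\eqref{eq:fbar} and~\eqref{eq:Phi}, we obtain
\begin{equation}\label{eq:Lam}
\Lambda_v\ge\ell e^{-\rho}+\sum_{c\in\cC}\Big(\Phi^c(I_U^c)-\sum_{u>I_U^c}p_u^c\,\Phi^c(I_U^c\cup\{u\})\Big)-O(1).
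\end{equation}

Define $\Psi_u(\sigma)=\Phi^c(I_U^c)$ if $c=\sigma_u$ lies in $\cC$ and $u$ is the last element of $I_U^c$. Otherwise let $\Psi_u(\sigma)=0$. Then $\sum_u\Psi_u=\sum_{c\in\cC}\Phi^c(I_U^c)$.

Recoloring a vertex of $U$ changes only the denominators in $\lambda^c$, by factors $1+O(\eps)$. It therefore moves $\lambda^c$ by $O(\eps)$ in $\ell_1$, and changes each value of $\Phi^c$ by $O(\eps)$. In $P_u\Psi_u=\sum_cp_u^c\Psi_u(\sigma^{u,c})$, the term $c=\sigma_u$ is $O(\eps)$. Hence
\[
P_u\Psi_u=\sum_{c\in\cC:\ u>I_U^c}p_u^c\,\Phi^c(I_U^c\cup\{u\})+O(\eps).
\]
So the sum in~\eqref{eq:Lam} equals $\sum_uQ_u\Psi_u+O(1)$.
\end{proof}

\begin{corollary}\label{cor:available}
If $U\subseteq N(v)$, then $\E[X_v^2/\Lambda_v]\le A_v/z(U)+O(\Delta^{-5/4})$.
\end{corollary}

\begin{proof}
Let $h=\max\{z(U)-\Lambda_v,0\}=O(\Delta)$. Multiply Lemma~\ref{lem:pointwise} by $X_v^2h$ and take expectations. As $Q_u$ is self-adjoint,
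\[
\E[X_v^2h^2]\le O(1)\sum_{u\in U}\E|Q_u(X_v^2h)|+O(\Delta).
\]
Let primes denote values after resampling the color of $u$. Then $|h-h'|\le1$ and
\[
\E|X_v^2-X_v'^2|\le\|X_v-X_v'\|\,\|X_v+X_v'\|\le2\sqrt{2D_{vu}}.
\]
So $\E|Q_u(X_v^2h)|=O(\Delta\sqrt{D_{vu}}+1)$. Since $D_v=O(1)$, we get $\E[X_v^2h^2]=O(\Delta^{3/2})$, and therefore $\E[X_v^2h]=O(\Delta^{3/4})$. Finally, $1/\Lambda_v\le1/z(U)+O(h/\Delta^2)$.
\end{proof}

We can now state the inequality at a single vertex that drives both proofs.

\begin{proposition}\label{prop:vertex}
For $t\in[1,2]$, $v\in V$ and $U\subseteq N(v)$,
\[
(2t-t^2)A_v+2tD_v+2t\sum_{u\in N(v)\setminus U}B_{uv}\le\frac{W^*(U)}{z(U)}+o(1).
\]
\end{proposition}

\begin{proof}
Write $k_c=|I_U^c|$. For a family $(Y^c)_{c\in[q]}$ of functions, put $\|Y\|_*^2=\bar w^2\,\E\sum_cw^{k_c}(Y^c)^2$. Since $p_v^c\le w^{k_c}/\Lambda_v$, Cauchy--Schwarz gives
\[
\Big|\sum_{u\in U}B_{uv}\Big|=\bar w\,\Big|\E\sum_cp_v^cx_v^cT_U^c\Big|\le\E[X_v^2/\Lambda_v]^{1/2}\,\|T_U\|_* .
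\]
Split $T_U^c=Y_0^c+Y_1^c$, where $Y_1^c$ collects the terms with $u\in I_U^c$. We have $(Y_1^c)^2\le\eps^2k_c\sum_{u\in I_U^c}X_u^2$, and $kw^k\bar w\le1$ for every $k$. Hence $\|Y_1\|_*^2\le\eps^2\Delta$.

Let $U'$ contain each vertex of $U$ independently with probability $\bar w$. For fixed $\sigma$ and $c$, the event $I_{U'}^c=\emptyset$ has probability $w^{k_c}$. Conditionally on this event, $T_{U'}^c$ has mean $\bar wY_0^c$. By Jensen's inequality, $\|Y_0\|_*^2$ is at most the mean of $W(U')$, and thus at most $W^*(U)=O(\Delta)$.

With Corollary~\ref{cor:available} this gives
\[
2t\Big|\sum_{u\in U}B_{uv}\Big|\le2t\sqrt{\frac{A_vW^*(U)}{z(U)}}+o(1)\le t^2A_v+\frac{W^*(U)}{z(U)}+o(1).
\]
Now multiply the identity of Lemma~\ref{lem:balance} by $2t$ and insert this bound.
\end{proof}

\section{Proof of Theorem~\ref{thm:expanded} for triangle-free graphs}\label{sec:tf}

It remains to bound $W(U)$. It only involves colorings in which $c$ is absent from $U$. We compare these with colorings in which $c$ appears a few times, and pay for the comparison with the terms $D_v$.

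The following notation is also used in Section~\ref{sec:refined}. Fix a nonempty set $U\subseteq V$ with $|U|\le\Delta$, and a color $c$. Define the following functions of $\sigma$:
\[
\lambda_u=p_u^c,\quad x_u=x_u^c,\quad k=|I_U^c|,\quad S=\sum_{u\in U}\lambda_u,\quad T=\sum_{u\in U}\lambda_ux_u,\quad H=\sum_{u\in U}\lambda_ux_u^2 .
\]
A superscript $(u)$ means evaluation at $\sigma^{u,c}$, and $\sum'_u$ runs over the $u\in U$ with $\sigma_u\ne c$. Let
\[
\Gamma_u=\sum_{v\in U}\lambda_v^{(u)}\big(x_v^{(u)}-x_v\big)^2,\qquad \Gamma={\sum_u}'\lambda_u\Gamma_u .
\]
The term $v=u$ in $\Gamma_u$ vanishes. Summing over the suppressed color $c$, Lemma~\ref{lem:same} and $D_v=O(1)$ give
\begin{equation}\label{eq:sums}
\sum_c\E H=\sum_{v\in U}A_v\le\Delta,\qquad \sum_c\E\Gamma\le\sum_{v\in U}D_v+O(1).
\end{equation}
For every function $Y\ge0$ and every $j\ge0$, \eqref{eq:resample} gives
\begin{equation}\label{eq:level}
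\E[\one_{k=j+1}Y]=\frac1{j+1}\sum_{u\in U}\E[\one_{\sigma_u=c}\one_{k=j+1}Y]\ge\frac1{j+1}\E\Big[\one_{k=j}{\sum_u}'\lambda_uY^{(u)}\Big].
\end{equation}

\begin{lemma}\label{lem:indep}
If $U$ is an independent set, then $W(U)\le\frac{25}{16}\sum_{v\in U}\big(\frac38A_v+D_v\big)+O(1)$.
\end{lemma}

\begin{proof}
Recoloring a vertex of $U$ does not change $\lambda$, and hence does not change $S$. For $b\ge0$ we have $(x'-x)^2+bx'^2\ge\frac b{1+b}x^2$ for all reals $x,x'$. So $\Gamma_u+bH^{(u)}\ge\frac b{1+b}H$. Define functions of $S$ by
\[
b_3=\frac38,\qquad b_j=\frac38+\frac{S\,b_{j+1}}{j+1+b_{j+1}}\quad(j=2,1,0).
\]
We claim that for $j=3,2,1,0$,
\[
\E\big[\one_{k\ge j}(\tfrac38H+\Gamma)\big]\ge\E[\one_{k=j}\,b_jH]-O(\eps)\E H.
\]
This is clear for $j=3$. To pass from $j+1$ to $j$, apply~\eqref{eq:level} to $Y=b_{j+1}H$. Then use the inequality above with $b=b_{j+1}/(j+1)$, together with $\sum'_u\lambda_u\ge S-j\eps$ on the event $k=j$.

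Solving the recursion gives
\[
b_0=\frac38+S\,\frac{513+240S+64S^2}{1881+304S+64S^2}.
\]
With $y=S-2\ge-2$, we find
\[
(1881+304S+64S^2)\big(b_0-\tfrac{16}{25}S\big)=13.775-22.6y+207.68y^2+23.04y^3.
\]
This is at least $13.775-22.6y+161.6y^2$, which is positive. Therefore $T^2\le SH\le\frac{25}{16}b_0H$. Now use the claim with $j=0$, sum over $c$, and apply~\eqref{eq:sums}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expanded} in case (b)]
Let $M=\max_v(\frac38A_v+D_v)$, so that $M\ge\frac38$ by~\eqref{eq:contra}. Choose $v$ attaining the maximum and let $U=N(v)$. This set is independent, so Lemma~\ref{lem:indep} gives $W^*(U)\le\frac{25}{16}|U|M+O(1)$. With $s=|U|/\ell\le\frac34$ we have $|U|/z(U)=se^s\le\frac34e^{3/4}<1.588$. Proposition~\ref{prop:vertex} with $t=\frac54$ now gives
\[
\tfrac52M=\tfrac{15}{16}A_v+\tfrac52D_v\le\tfrac{25}{16}\cdot1.588\,M+o(1)\le2.49M+o(1),
\]
a contradiction.
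\end{proof}

\section{Refined bounds for neighborhoods that contain edges}\label{sec:refined}

From now on we are in case (a), so $\eps=2/\Delta$. If $U$ contains edges, then giving color $c$ to one of its vertices suppresses $c$ at others, and the proof of Lemma~\ref{lem:indep} breaks down. We compensate by keeping the terms $B_{uv}$ inside $U$. Define
\[
\mathcal E(U)=\sum_{v\in U}(A_v+2D_v)+2\sum_{\{u,v\}\text{ edge in }U}B_{uv},\qquad
\kappa(U)=\frac{4\eps|U|}{3+4\eps|U|}.
\]

\begin{proposition}\label{prop:local}
For every $U\subseteq V$ with $|U|\le\Delta$, we have $W(U)\le\kappa(U)\,\mathcal E(U)+O(1)$.
\end{proposition}

We may assume that $U\ne\emptyset$, and we keep the notation of Section~\ref{sec:tf}. Note that $S\le\eps|U|\le2$. For $u,v\in U$, let $a_{uv}=\bar w$ if $u$ and $v$ are adjacent, and $a_{uv}=0$ otherwise. Put
\[
s_u=\sum_{v\in U}(1-a_{uv})\lambda_v\in(0,S],\qquad y_u=\sum_{v\in U}(1-a_{uv})\lambda_vx_v,
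\]
so that $y_u^2/s_u\le H$. Put also
\begin{equation}\label{eq:R}
R=H+\sum_{u,v\in U}a_{uv}\lambda_u\lambda_vx_ux_v=T^2+\sum_{u\in U}\lambda_u(x_u^2-x_uy_u).
\end{equation}
By~\eqref{eq:sums} and the definition of $B_{uv}$,
\begin{equation}\label{eq:energy}
\sum_c\E[R+2\Gamma]\le\mathcal E(U)+O(1).
\end{equation}
We need three elementary inequalities, one for each of the cases $k\ge2$, $k=1$ and $k=0$.

\begin{lemma}\label{lem:algebra}
At every $\sigma$ the following hold.
\begin{itemize}
\item[(i)] $R\ge T^2/S$.
\item[(ii)] $R+\frac25\sum_u\lambda_uy_u^2/s_u\ge(1+\frac25S)\,T^2/S$.
\item[(iii)] $R+\sum_u\lambda_u(\frac23+\frac18s_u)\,y_u^2/s_u\ge(1+\frac3{4S})\,T^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Let $T_\pm=\sum_u\lambda_u\max\{\pm x_u,0\}$. Then $H\ge(T_++T_-)^2/S$. Since $0\le a_{uv}\le1$ and $S\le2$, the double sum in~\eqref{eq:R} is at least $-2T_+T_-\ge-4T_+T_-/S$. Adding the two bounds gives $(T_+-T_-)^2/S=T^2/S$.

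(ii) Apply (i) to $\frac15R$, and the second expression in~\eqref{eq:R} to $\frac45R$. Since $2x_uy_u\le Sx_u^2+y_u^2/s_u$, the left side of (ii) is at least
\[
\frac{T^2}{5S}+\frac45T^2+\frac25(2-S)H.
\]
Inserting $H\ge T^2/S$ gives the claim.

(iii) By~\eqref{eq:R}, the left side equals $T^2+\Theta$, where
\[
\Theta=\sum_u\lambda_u\Big[\Big(x_u-\frac{y_u}2\Big)^2+\frac{16-3s_u}{24s_u}\,y_u^2\Big].
\]
As $a_{uv}$ is symmetric, $\sum_u\lambda_uy_u=\sum_u\lambda_us_ux_u$. Hence
\[
T=\sum_u\lambda_u\Big[\frac{3-s_u}3\Big(x_u-\frac{y_u}2\Big)+\frac{5-s_u}6\,y_u\Big].
\]
By Cauchy--Schwarz, $T^2\le\Theta\sum_u\lambda_u\varphi(s_u)$, where
\[
\varphi(s)=\frac{(3-s)^2}9+\frac{2s(5-s)^2}{3(16-3s)}.
\]
For $0\le s\le2$ and $r=2-s$,
\[
9(16-3s)\big(\tfrac43-\varphi(s)\big)=48-63s+26s^2-3s^3=2-5r+8r^2+3r^3>0.
\]
So $T^2\le\frac43S\Theta$, which proves (iii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
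We first show that if $u\in U$, $\sigma_u\ne c$ and $b\ge0$, then
\begin{equation}\label{eq:step}
2\Gamma_u+b\,\frac{(T^{(u)})^2}{S^{(u)}}\ge\frac{2b}{2+b}\cdot\frac{y_u^2}{s_u}-O(\eps)H.
\end{equation}
Let $\tilde y=\sum_v\lambda_v^{(u)}x_v$. Then $|\tilde y|\le|T^{(u)}|+(S^{(u)}\Gamma_u)^{1/2}$. By Cauchy--Schwarz, the left side of~\eqref{eq:step} is at least $\frac{2b}{2+b}\,\tilde y^2/S^{(u)}$. By~\eqref{eq:change}, $\lambda_v^{(u)}=(1+O(\eps))(1-a_{uv})\lambda_v$ for every $v\in U$. Hence
\[
S^{(u)}=(1+O(\eps))s_u,\qquad \tilde y=y_u+O(\eps)\sqrt{s_uH}.
\]
This gives $\tilde y^2/S^{(u)}=y_u^2/s_u+O(\eps)H$, and~\eqref{eq:step} follows.

Let $\cA_j=\E[\one_{k\ge j}(R+2\Gamma)]$. By Lemma~\ref{lem:algebra}(i), $\cA_2\ge\E[\one_{k=2}T^2/S]$. By~\eqref{eq:level},
\[
\cA_1\ge\E\Big[\one_{k=1}\Big(R+{\sum_u}'\lambda_u\Big(2\Gamma_u+\frac{(T^{(u)})^2}{2S^{(u)}}\Big)\Big)\Big].
\]
Apply~\eqref{eq:step} with $b=\frac12$, for which $\frac{2b}{2+b}=\frac25$. The sum $\sum'$ omits one vertex $u$, and for that vertex $\lambda_uy_u^2/s_u\le\eps H$. So Lemma~\ref{lem:algebra}(ii) gives
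\[
\cA_1\ge\E\big[\one_{k=1}(1+\tfrac25S)\,T^2/S\big]-O(\eps)\E H.
\]
Using~\eqref{eq:level} once more,
\[
\cA_0\ge\E\Big[\one_{k=0}\Big(R+\sum_u\lambda_u\Big(2\Gamma_u+\big(1+\tfrac25S^{(u)}\big)\frac{(T^{(u)})^2}{S^{(u)}}\Big)\Big)\Big]-O(\eps)\E H.
\]
Apply~\eqref{eq:step} with $b=1+\frac25S^{(u)}=1+\frac25s_u+O(\eps)$. For $b=1+\frac25s$ and $0\le s\le2$,
\[
\frac{2b}{2+b}=\frac23+\frac{8s}{3(15+2s)}\ge\frac23+\frac s8 .
\]
Lemma~\ref{lem:algebra}(iii) and $S\le\eps|U|$ now give
\[
\cA_0\ge\Big(1+\frac3{4\eps|U|}\Big)\E[\one_{k=0}T^2]-O(\eps)\E H.
\]
The factor in parentheses is $1/\kappa(U)$. Summing over $c$ and using~\eqref{eq:sums} and~\eqref{eq:energy} finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{thm:expanded} for general graphs}\label{sec:general}

Edges inside $U$ make $z(U)$ smaller. In return, each such edge can be removed from the set examined at the next step by one of its endpoints, much as in Weitz's tree of self-avoiding walks~\cite{Weitz}. The two effects nearly cancel. A different trade-off between sparse and dense neighborhoods underlies~\cite{BBR}.

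\begin{proof}[Proof of Theorem~\ref{thm:expanded} in case (a)]
For $U\subseteq N(v)$, put
\[
Y_v(U)=A_v+2D_v+2\sum_{u\in N(v)\setminus U}B_{uv}.
\]
Proposition~\ref{prop:vertex} with $t=1$ says that
\begin{equation}\label{eq:Y}
Y_v(U)\le\frac{W^*(U)}{z(U)}+o(1).
\end{equation}
Call a constant $M>0$ \emph{admissible} if $Y_v(U)\le M|U|/\Delta+o(1)$, uniformly over $v$ and $U\subseteq N(v)$. Some constant is admissible, because $W^*(U)\le2|U|$ and $z(U)$ has order $\Delta$. No constant $M<1$ is admissible, because $Y_v(N(v))\ge A_v$ and $\max_vA_v=1$. We obtain a contradiction by showing that if $M$ is admissible, then so is $0.993M$.

Let $M$ be admissible. Take any $U\subseteq V$ with $|U|\le\Delta$, and order it. For $u\in U$, let $U_u$ be $N(u)$ with the earlier vertices of $U$ removed. Every edge inside $U$ is removed exactly once, so
\[
\mathcal E(U)=\sum_{u\in U}Y_u(U_u)\le M\sum_{u\in U}\frac{|U_u|}\Delta+o(\Delta)\le M\Big(|U|-\frac{e(U)}\Delta\Big)+o(\Delta).
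\]
Both $\kappa(U)$ and $|U|-e(U)/\Delta$ are nonnegative and nondecreasing under inclusion. Applying Proposition~\ref{prop:local} to all subsets of $U$ therefore gives
\begin{equation}\label{eq:Wstar}
W^*(U)\le M\kappa(U)\Big(|U|-\frac{e(U)}\Delta\Big)+o(\Delta).
\end{equation}

Now let $U\subseteq N(v)$. If $U$ is empty, then $Y_v(U)\le o(1)$ by~\eqref{eq:Y}. Otherwise put $s=|U|/\ell\in(0,\frac23]$ and $\beta=2e(U)/(\Delta|U|)$. Then
\[
\ell=\frac\Delta{2(1-s)},\qquad \eps|U|=\frac s{1-s},\qquad \kappa(U)=\frac{4s}{3+s},\qquad z(U)=\ell e^{-s(1+\beta)}.
\]
By~\eqref{eq:Y} and~\eqref{eq:Wstar},
\[
Y_v(U)\le\frac{M|U|}\Delta\cdot\frac{4(1-s)e^{s}}{3+s}\cdot s(2-\beta)e^{s\beta}+o(1).
\]
With $y=s(2-\beta)$, the last factor is $ye^{2s-y}\le e^{2s-1}$. Hence
\[
Y_v(U)\le\psi(s)\frac{M|U|}\Delta+o(1),\qquad\text{where }\psi(s)=\frac{4(1-s)e^{3s-1}}{3+s}.
\]
The logarithmic derivative of $\psi$ is $3-4/((1-s)(3+s))$. It is decreasing on $[0,1)$ and vanishes at $s_0=\sqrt{8/3}-1$. So $\psi(s)\le\psi(s_0)=0.9928\ldots<0.993$, and $0.993M$ is admissible.
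\end{proof}

\section{Further remarks and conclusions}

\paragraph{The constant $3/2$.}
The hypothesis in case (a) is used at two points. Lemma~\ref{lem:algebra} needs $S\le2$, and the inequality $\psi<1$ holds with less than one percent to spare. One visible loss is that we bound every probability $p_u^c$ inside $U$ by $1/(q-\Delta)$, although Corollary~\ref{cor:available} suggests that this bound is rarely attained. We have not turned this observation into a better constant.

\paragraph{Comparison with the spectral gap.}
Applying Theorem~\ref{thm:expanded} to an eigenfunction shows that every nonzero eigenvalue of $\cL$ is at least $1/K$. Conversely, such a gap is equivalent to the inequality of Theorem~\ref{thm:expanded} with both maxima replaced by $\ell_2$ norms over $v$. For proper colorings, Yang~\cite{Yang} proves this $\ell_2$ version for $q\ge(1+1/e+\gamma)\Delta$. Whether the maximum norm version holds in that range on general graphs is a natural next question.

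\paragraph{The conjectured range.}
Zero-freeness for $q\ge\Delta+2$ remains open, and so does the case $q\ge(1+\gamma)\Delta$ with small $\gamma>0$ and large $\Delta$. Our error terms decay slowly with $\Delta$, so small degrees would need sharper forms of Lemma~\ref{lem:balance} and Corollary~\ref{cor:available}.

\end{document}
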